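\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{definition}[theorem]{DEFINITION}
\newtheorem{assumption}[theorem]{ASSUMPTION}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\tP}{\tilde\Psi}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{The Aharonov-Bohm Ansatz and the Theorems of Runge-Gross and van Leeuwen
without Analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
\medskip
\noindent
Time-dependent density functional theory rests on two statements about the
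many-body Schr\"odinger equation. According to Runge and Gross [Phys. Rev. Lett.
{\bf 52} (1984) 997], the density and the initial state determine the external
potential. According to van Leeuwen [Phys. Rev. Lett. {\bf 82} (1999) 3863], a given
density can be produced with any interaction, in particular by the non-interacting
Kohn-Sham system. Both arguments use Taylor series in time, which in general do not
exist for Coulomb systems. It has been an open problem whether the statements are
true without analyticity. We prove that they are true on the torus, where the
density is positive. Our uniqueness theorem needs no continuity of the potentials in
time, and it allows Coulomb repulsion and point nuclei. It also holds in Euclidean
space for potentials that differ in a compact set where the density is positive, and
it has a counterpart for currents and magnetic potentials. Our existence theorem
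produces every smooth positive density from every compatible initial state in a
natural class, with smooth or Coulomb interactions. It is local in time in general,
and global in one dimension for smooth interactions and states. The method comes from
the high-velocity estimates of Ballesteros and Weder for the Aharonov-Bohm Ansatz. We
compare one solution with the other one multiplied by a Dirac factor. For the best
factor the unknown potential cancels exactly, and the error satisfies a Gronwall
inequality.

\section{Introduction}

The wave function of $N$ electrons depends on $3N$ space variables, and it cannot be
computed unless $N$ is very small. The density depends on three. Time-dependent
density functional theory works with the density alone, and it is a standard tool for
excitations and electron dynamics in molecules and solids. It needs two facts. The
first is that two external potentials that produce the same density from the same
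initial state differ by a function of time. The second is that the density of the
interacting system is also the density of a system of independent particles in some
potential, the Kohn-Sham potential.

Runge and Gross \cite{rg} obtained the first statement in 1984. They differentiate
the density repeatedly at the initial time and recover the Taylor coefficients of the
potential one after the other. Van Leeuwen \cite{vl} used the same recursion to
construct a formal power series for the Kohn-Sham potential. Ghosh and Dhara
\cite{gd} and Vignale \cite{vi} extended these arguments to currents and vector
potentials. In all these works the potentials have to be analytic in time.

This restriction is serious. Yang, Maitra and Burke \cite{ymb} showed that Coulomb
cusps can make the evolution non-analytic in time. Fournais, Lampart, Lewin and
S{\o}rensen \cite{flls} gave a rigorous form to the Runge-Gross argument for smooth
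interactions and smooth potentials that are analytic in time. They also showed that
in the presence of Coulomb singularities the recursion in general stops after
finitely many steps.

Several ways around the Taylor series have been explored. The linearized problem at a
ground state can be treated by Laplace transform \cite{vl2}. On a finite lattice the
problem becomes an ordinary differential equation \cite{ft}. In the continuum it can
be written as a nonlinear Schr\"odinger equation \cite{mtwb,to}, or as a fixed point
problem \cite{rvl}. However, the nonlinearity loses derivatives, and the estimate on
which the fixed point argument depends has not been established; see the review
\cite{rpvl}. To our knowledge the following question has remained open for the
interacting continuum problem: do uniqueness and existence hold when nothing is
analytic?

In this paper we give a positive answer. We assume no analyticity, either in time or
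in space. On the torus we prove that two solutions with the same initial state and
the same positive density have the same potential, up to a function of time. We only
ask that the wave functions be Lipschitz in the position of one particle, with values
in the square integrable functions of the others. We verify this condition for
electrons with Coulomb repulsion and point nuclei, driven by a potential that is
integrable in time with values in $W^{3,\infty}$. In $\R^d$ the same result holds if
the potentials agree outside a compact set on which the density is positive.

Our starting point is the proof by Ballesteros and Weder \cite{bw} of the validity of
the Aharonov-Bohm Ansatz \cite{ab}, which builds on the method of Enss and Weder
\cite{ew}. For a particle with velocity $\mathbf v$ the coupling $\mathbf v\cdot A$
is too large to be treated as a perturbation. In \cite{bw} the reference evolution is
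multiplied by a Dirac factor, chosen so that this term cancels in Duhamel's formula,
and what remains is estimated uniformly in the velocity. We meet a term of the same
order, namely the difference of the two potentials, and we remove it in the same way.
The new point is that this difference is unknown. Hence the phase cannot be a line
integral of a given potential. We define it instead by a minimization problem that
involves only the two wave functions, and we estimate its gradient with the
continuity equation.

The same cancellation closes the higher energy estimates. In this way we prove, on
the torus, that every smooth positive density is produced by a unique smooth
potential, for a positive time. The interaction can be smooth, zero or Coulomb. In
particular, the Kohn-Sham potential of a Coulomb system in a smooth external
potential exists. In one dimension, for smooth interactions and initial states, the
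potential exists for as long as the prescribed density is smooth and positive.

We state what we do not prove. We do not go beyond the time when the density vanishes
in the region where the potentials may differ. In $\R^d$ we do not treat potentials
that differ near infinity, as \cite{flls} does in the analytic case. The existence
theorem is for the torus, it does not include point nuclei, and for $d\ge2$ it is
local in time.

The contents are as follows. Section 2 fixes the setting. In Section 3 we construct
the best Dirac factor and we estimate the error of the Ansatz. Section 4 contains the
uniqueness results, Theorems \ref{t4.2}, \ref{t4.3} and \ref{t4.4}. Section 5
contains the existence results, Theorems \ref{t5.5} and \ref{t5.6} and Corollary
\ref{c5.7}. The regularity of Coulomb systems is proven in the Appendix.

Some of our tools have well-known antecedents. Fixing a relative phase by making an
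overlap real is the prescription of Pancharatnam \cite{pa}. The Gronwall argument is
of the relative energy type \cite{da}. The use of the force balance as an elliptic
equation for the potential is due to van Leeuwen \cite{vl}. For two orbitals and
constant density the Kohn-Sham problem is the incompressible Schr\"odinger flow of
\cite{ck}, a relative of the Schr\"odinger map equation. The modified energy in
Theorem \ref{t5.6} is modelled on those known for Schr\"odinger maps; see \cite{ssb}
for that equation. The factor that removes the cusps in the Appendix is taken from
\cite{hhs}.

We end with our notation. The space $X$ is $\R^d$ or $\T^d:=\R^d/(2\pi\Z)^d$. Scalar
products are antilinear in the first entry, and $H^s$ are the Sobolev spaces. For a
function $f$ on $X$ we write $\hat f:=\sum_{j=1}^Nf(x_j)$. Integrals without a domain
are over $X$, and $\|\cdot\|_p$ is the norm of $L^p(X)$. The constants $C$ may change
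from line to line.

\section{Preliminary Results}

\subsection{The Hamiltonian}

We consider $N\ge1$ identical particles with $q\ge1$ spin states. Let $\cH$ be the
space of antisymmetric, or else of symmetric, functions in
$L^2((X\times\{1,\dots,q\})^N)$, with scalar product $\langle\cdot,\cdot\rangle$ and
norm $\|\cdot\|$. We put $\cH^s:=\cH\cap H^s$, and $\cH^{-1}$ is the dual of $\cH^1$.

\begin{assumption}\label{a2.1}{\rm
The magnetic potential $A$ belongs to $L^\infty([0,T]\times X;\R^d)$. The electric
potential $V$ is real and measurable, and for almost every $t$ the quadratic form of
$|V(t,\cdot)|$ is bounded on $H^1(X)$. The interaction $W$ is a real symmetric
function on $X^N$, and the quadratic form of $|W|$ is bounded on $\cH^1$.}
\end{assumption}

The Hamiltonian is the operator from $\cH^1$ to $\cH^{-1}$ given by
\begin{equation}\label{2.1}
H(A,V):=\sum_{j=1}^N\Big[\big(-i\nabla_j-A(t,x_j)\big)^2+V(t,x_j)\Big]+W .
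\end{equation}
A \emph{solution} is a function $\Psi\in C([0,T];\cH^1)$, with $\|\Psi(t)\|=1$, that
is absolutely continuous with values in $\cH^{-1}$ and satisfies
\begin{equation}\label{2.2}
i\partial_t\Psi=H(A,V)\Psi
\end{equation}
for almost every $t$. We call $t\in(0,T)$ a \emph{good time} if the solutions under
consideration are differentiable in $\cH^{-1}$ at $t$, they satisfy their equations
at $t$, and the hypotheses on the potentials hold at $t$. Almost every time is good.

\subsection{The Density and the Current}

We regard a wave function as a function of $x=x_1$ with values in the Hilbert space
$\cK$ of square integrable functions of $x_2,\dots,x_N$ and of all the spins. The
scalar product of $\cK$ is normalized by
\begin{equation}\label{2.3}
(\Theta,\Psi)(x):=N\sum_{\rm spins}\int_{X^{N-1}}
\overline{\Theta}\,\Psi\,(x,x_2,\dots,x_N)\,dx_2\cdots dx_N ,
\end{equation}
and $|\Psi|^2:=(\Psi,\Psi)$. Thus $\int(\Theta,\Psi)=N\langle\Theta,\Psi\rangle$. The
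symbol $\nabla$ is the gradient in $x$, and $D_A:=\nabla-iA(t,x)$. By symmetry, for
$\Theta,\Psi\in\cH^1$,
\begin{equation}\label{2.4}
\langle\Theta,H(A,V)\Psi\rangle
=\int\big[(D_A\Theta,D_A\Psi)+V(\Theta,\Psi)\big]+\langle\Theta,W\Psi\rangle .
\end{equation}
The density and the current are
$$
\rho:=|\Psi|^2,\qquad j:=\im(\Psi,D_A\Psi).
$$

Let $\Psi$ and $\tP$ be solutions with Hamiltonians $H$ and $\tilde H$. Let $B$ be a
bounded operator on $\cH$ such that $B$ and $B^*$ are bounded on $\cH^1$. The product
rule for the pairing of $\cH^1$ with $\cH^{-1}$ gives, at every good time,
\begin{equation}\label{2.5}
\frac d{dt}\langle B\tP,\Psi\rangle
=i\langle\tilde H\tP,B^*\Psi\rangle-i\langle B\tP,H\Psi\rangle .
\end{equation}
Taking $\tP=\Psi$ and $B=\hat\varphi$, with $\varphi$ real, bounded and Lipschitz, we
obtain the continuity equation,
\begin{equation}\label{2.6}
\frac d{dt}\int\varphi\,\rho=2\int\nabla\varphi\cdot j .
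\end{equation}

\begin{definition}\label{d2.2}{\rm
A solution is \emph{regular} if
$$
\sup_{0\le t\le T}\ \operatorname*{ess\,sup}_{x\in X}\big(|\Psi|+|\nabla\Psi|\big)<\infty .
$$}
\end{definition}

For a regular solution the map $x\mapsto\Psi(t,x)\in\cK$ is bounded and Lipschitz,
uniformly in $t$. By Sobolev's inequality for functions with values in $\cK$, any
solution that is bounded in $\cH^s$ with $s>1+d/2$ is regular. Coulomb systems are
considered in the Appendix.

If $f\ge0$ has Lipschitz constant $L$, integration over a ball around a point gives
\begin{equation}\label{2.7}
\sup f\le C\big(L^{d/(d+1)}\|f\|_1^{1/(d+1)}+\|f\|_1\big).
\end{equation}
The density of a regular solution is uniformly Lipschitz in $x$, and it is continuous
in $t$ with values in $L^1$. By (\ref{2.7}) it is jointly continuous.

\section{Uniform Estimates}

In this section we work under the following hypothesis.

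\begin{assumption}\label{a3.1}{\rm
$\Psi$ and $\tP$ are regular solutions with potentials $(A,V)$ and
$(\tilde A,\tilde V)$, with the same interaction $W$, and with the same density
$\rho$ on $[0,T]\times X$. There is a non-empty compact set $K\subset X$ such that
\begin{enumerate}
\item $\rho>0$ on $[0,T]\times K$,
\item $V=\tilde V$ and $A=\tilde A$ outside $K$.
\end{enumerate}
If $X=\T^d$ we allow $K=X$, and then the second condition is void.}
\end{assumption}

We denote the two currents by $j$ and $\tilde j$. Let
$\mu(x):=\min\{1,\operatorname{dist}(x,K)\}^2$. If $K=X$, then $\mu=0$. By
continuity and compactness there is $c_0>0$ such that
\begin{equation}\label{3.1}
\rho+\mu\ge c_0,\qquad|\nabla\mu|\le2\sqrt\mu,\qquad
\mu\,(V-\tilde V)=0,\qquad\mu\,(A-\tilde A)=0 .
\end{equation}

\subsection{The Best Dirac Factor}

For a measurable function $u:X\to\mathbb C$ with $|u|\le1$, let $\Gamma_u$ be
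multiplication by $\prod_{j=1}^Nu(x_j)$. If $u=e^{i\lambda}$, then
$\Gamma_u=e^{i\hat\lambda}$ is the Dirac factor of $N$ particles, and $\Gamma_u\tP$
is an Ansatz of Aharonov-Bohm type for $\Psi$. We define
\begin{equation}\label{3.2}
F_t(u):=2-2\re\langle\Gamma_u\tP(t),\Psi(t)\rangle+2\int\mu\,(1-\re u),
\qquad\cD(t):=\inf_{|u|\le1}F_t(u).
\end{equation}
Note that $0\le\cD(t)\le F_t(1)<\infty$, and that
\begin{equation}\label{3.3}
F_t(u)=\|\Psi-\Gamma_u\tP\|^2+\int\mu\,|u-1|^2\qquad\hbox{if }|u|=1 .
\end{equation}
The function $\cD$ is continuous, because the first term in $F_t(u)$ that depends on
$t$ is continuous uniformly in $u$.

\begin{lemma}\label{l3.2}
The infimum in (\ref{3.2}) is attained. There are $\varepsilon_0>0$ and $L$,
independent of $t$, with the following property. If $\cD(t)\le\varepsilon_0$, every
minimizer $u$ agrees almost everywhere with a function of modulus one and Lipschitz
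constant at most $L$. Moreover,
\begin{equation}\label{3.4}
G:=(\Gamma_u\tP,\Psi)+\mu\,\bar u\quad\hbox{is real, and}\quad G\ge c_0/2 .
\end{equation}
\end{lemma}

\noindent{\it Proof:}
The unit ball of $L^\infty(X)$ is sequentially weak-$*$ compact. If $u_k\to u$
weak-$*$ in this ball, then $\prod_ju_k(x_j)\to\prod_ju(x_j)$ weak-$*$, since finite
sums of product functions are dense in $L^1(X^N)$. The last term of $F_t$ is the
supremum of the integrals over bounded sets, so that it is lower semicontinuous.
Hence, there is a minimizer $u$.

Let $\Gamma_u'$ be multiplication by $\prod_{j\ge2}u(x_j)$. This is a contraction of
$\cK$ that does not depend on $x$. Put
$$
g:=(\Gamma_u'\tP,\Psi).
$$
As the densities agree, $|g|\le\rho$. As both solutions are regular, $g$ is
Lipschitz with a constant independent of $t$ and $u$.

Suppose that $|u_1|\le1$ and that $u_1=u$ outside a bounded set. We differentiate
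$F_t(u+\epsilon(u_1-u))$ at $\epsilon=0+$. By symmetry the $N$ factors of $\Gamma_u$
give the same contribution, and we obtain
$$
\re\int\overline{(u_1-u)}\,(g+\mu)\le0 .
$$
Since $u_1$ is arbitrary, $\bar u(g+\mu)=|g+\mu|$ almost everywhere. The left-hand
side is $G$.

The function $f:=\rho+\mu-|g+\mu|$ is non-negative and uniformly Lipschitz, and
$$
\int f=N\big(1-\re\langle\Gamma_u\tP,\Psi\rangle\big)+\int\mu\,(1-\re u)
\le\frac N2\,\cD(t).
$$
By (\ref{2.7}), $f\le c_0/2$ if $\varepsilon_0$ is small. Then $|g+\mu|\ge c_0/2$
everywhere, and $u=(g+\mu)/|g+\mu|$ has the stated properties.
\hfill$\Box$

\subsection{The Error of the Ansatz}

Let $t$ be a good time with $\cD(t)\le\varepsilon_0$, and let $u$ be a minimizer at
that time. We denote
$$
\Xi:=\Gamma_u\tP,\qquad\Phi:=\Psi-\Xi,\qquad
Z:=D_A\Psi,\qquad\tilde Z:=\Gamma_uD_{\tilde A}\tP ,
$$
$$
\alpha:=-i\bar u\nabla u,\qquad a:=A-\tilde A-\alpha .
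$$
The vector field $\alpha$ is real and bounded. Locally, it is the gradient of the
phase of $u$. The field $a$ is the part of $A-\tilde A$ that the Dirac factor does
not account for. By direct calculation,
\begin{equation}\label{3.5}
D_A\Xi=\tilde Z-ia\,\Xi,\qquad
\Gamma_uD_{\tilde A}(\Gamma_u^*\Psi)=Z+ia\,\Psi .
\end{equation}
Furthermore, since the densities agree,
\begin{equation}\label{3.6}
(\Psi,Z)=\tfrac12\nabla\rho+ij,\qquad
(\Xi,\tilde Z)=\tfrac12\nabla\rho+i\tilde j .
\end{equation}
By regularity and (\ref{3.3}),
\begin{equation}\label{3.7}
|Z|+|\tilde Z|\le C,\qquad
\int\big(|\Phi|^2+\mu|u-1|^2\big)\le N\,\cD(t).
\end{equation}

\begin{lemma}\label{l3.3}
We have that
\begin{equation}\label{3.8}
G\,a+j-\tilde j=R,\qquad\hbox{where}\quad\|R\|_2\le C\,\cD(t)^{1/2}.
\end{equation}
\end{lemma}

\noindent{\it Proof:}
We differentiate $G=(\Xi,\Psi)+\mu\bar u$. By (\ref{3.1}), $\mu\alpha=-\mu a$. Then,
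by (\ref{3.5}),
$$
\nabla G=(D_A\Xi,\Psi)+(\Xi,D_A\Psi)-i\alpha\mu\bar u+\bar u\nabla\mu
=(\tilde Z,\Psi)+(\Xi,Z)+iaG+\bar u\nabla\mu .
$$
We write $\Psi=\Xi+\Phi$ in the first term and $\Xi=\Psi-\Phi$ in the second. As $G$
is real, the imaginary part of this identity and (\ref{3.6}) give (\ref{3.8}) with
$$
R=\im(\Phi,Z+\tilde Z)+(\im u)\nabla\mu .
$$
The estimate follows from (\ref{3.7}), since
$|\im u|\,|\nabla\mu|\le2\sqrt\mu\,|u-1|$.
\hfill$\Box$

\begin{lemma}\label{l3.4}
With $u$ kept fixed,
\begin{equation}\label{3.9}
\frac d{ds}F_s(u)\Big|_{s=t}=2\int a\cdot\re(\Phi,Z+\tilde Z).
\end{equation}
\end{lemma}

\noindent{\it Proof:}
Since $u$ is Lipschitz we can take $B=\Gamma_u$ in (\ref{2.5}). We evaluate both
terms with (\ref{2.4}) and (\ref{3.5}). The interaction commutes with $\Gamma_u$ and
it cancels. The term $(\tilde Z,Z)$ also cancels. What remains is
$$
\frac d{ds}\langle\Gamma_u\tP(s),\Psi(s)\rangle\Big|_{s=t}
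=-\int a\cdot\big[(\tilde Z,\Psi)-(\Xi,Z)\big]-i\int(V-\tilde V)\,(\Xi,\Psi).
$$
By (\ref{3.4}), $\im(\Xi,\Psi)=\mu\im u$. Hence, by (\ref{3.1}), the last term has
real part zero. By (\ref{3.6}),
$$
\re\big[(\tilde Z,\Psi)-(\Xi,Z)\big]=\re(\Phi,Z+\tilde Z),
$$
and (\ref{3.9}) follows.
\hfill$\Box$

\medskip
These lemmata combine into the following estimate.

\begin{theorem}\label{t3.5}
Let $I\subset[0,T]$ be a closed interval on which $\cD\le\varepsilon_0$. Suppose that
for almost every $t\in I$ one of the following conditions holds.
\begin{enumerate}
\item $j=\tilde j$.
\item $A=\tilde A$, and every minimizer is of the form $u=e^{i\lambda}$ with
$\lambda$ a real Lipschitz function on $X$.
\end{enumerate}
Then $\|a\|_2^2\le C\cD(t)$ for almost every $t\in I$, and
\begin{equation}\label{3.10}
\cD(t)\le e^{C(t-s)}\,\cD(s),\qquad s,t\in I,\quad s\le t .
\end{equation}
The constant $C$ does not depend on $V$, $\tilde V$ or $W$, other than through $c_0$
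and the bounds in Definition \ref{d2.2}.
\end{theorem}

\noindent{\it Proof:}
The currents are bounded and integrable. Then, by (\ref{3.4}) and (\ref{3.8}),
$a\in L^2$. We claim that
$$
\int a\cdot(j-\tilde j)=0 .
$$
This is obvious in the first case. In the second case $a=-\nabla\lambda$. We apply
(\ref{2.6}) to both solutions with $\varphi=\max\{-k,\min\{\lambda,k\}\}$. The
left-hand sides agree, because the densities do. The claim follows by dominated
convergence as $k\to\infty$.

We multiply (\ref{3.8}) by $a$ and integrate. This gives
$(c_0/2)\|a\|_2^2\le\|a\|_2\|R\|_2$, and then $\|a\|_2^2\le C\cD$.

Let $u_s$ be a minimizer at time $s\in I$. By Lemma \ref{l3.2} the operators
$\Gamma_{u_s}$ and their adjoints are uniformly bounded on $\cH^1$. Hence, for
$s,t\in I$,
$$
\cD(t)-\cD(s)\le F_t(u_s)-F_s(u_s)
\le C\big(\|\Psi(t)-\Psi(s)\|_{\cH^{-1}}+\|\tP(t)-\tP(s)\|_{\cH^{-1}}\big).
$$
Thus, $\cD$ is absolutely continuous on $I$. Let $t$ be a good time in the interior
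of $I$ where $\cD$ is differentiable. The function $s\mapsto F_s(u_t)-\cD(s)$ is
non-negative and it vanishes at $s=t$. Therefore, $\cD'(t)$ is given by (\ref{3.9}).
By (\ref{3.7}),
$$
\cD'(t)\le C\|a\|_2\,\cD(t)^{1/2}\le C\,\cD(t).
$$
Gronwall's inequality gives (\ref{3.10}).
\hfill$\Box$

\subsection{Physical Interpretation}

The remarks in this subsection are heuristic and they are not used in the proofs.

A Fourier mode of $V-\tilde V$ with a large wave vector $k$ gives a velocity of order
$|k|$ to one particle. If the densities agree, the force balance (\ref{5.3}) below
bounds this mode only by $|k|\,\|\Psi-\tP\|$. A direct comparison of $\Psi$ with
$\tP$ therefore fails by one power of the velocity. This is the order of the term
$\mathbf v\cdot A$ in the Aharonov-Bohm problem. As in that problem, the large term
only turns the phase. Lemma \ref{l3.4} says that the best Dirac factor absorbs it
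completely.

The price is the vector potential $\alpha$. By Lemma \ref{l3.3}, $\alpha$ would
change the current at leading order. A gradient field cannot do so without changing
the density, and for this reason $\alpha$ is small. On the torus there is one
exception: $\alpha$ may carry an integer number of flux quanta through a cycle. We
exclude this in the next section by continuity in time.

\section{The Runge-Gross Theorem}

We first show how to recover the potential from the state.

\begin{lemma}\label{l4.1}
Let $\Psi$ and $\tP$ be regular solutions with the same $A$ and $W$, and with
electric potentials $V$ and $\tilde V$. Suppose that $\Psi(t)=\zeta(t)\tP(t)$ for all
$t$, with $\zeta(t)\in\mathbb C$. Then, at every good time, $U:=V-\tilde V$ is almost
everywhere constant in a neighborhood of each point where $\rho>0$.
\end{lemma}

\noindent{\it Proof:}
By (\ref{2.5}), $\zeta=\langle\tP,\Psi\rangle$ is differentiable at good times.
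Comparing the two equations we find that $\hat U\Psi=c\Psi$, for a number $c$. Both
sides are locally integrable functions with the symmetry of $\cH$, so that the
equality holds almost everywhere. By Fubini's theorem, for almost every $x$,
$$
U(x)=c-\sum_{j\ge2}U(x_j)\quad\hbox{almost everywhere on the set where }\Psi(x)\ne0 .
$$
If $x$ and $y$ are two such points and $(\Psi(x),\Psi(y))\ne0$, the two sets meet in
a set of positive measure, and then $U(x)=U(y)$. As $\Psi$ is continuous with values
in $\cK$, we have $(\Psi(x),\Psi(y))\ne0$ for all $x,y$ near a point where $\rho>0$.
\hfill$\Box$

\medskip
We can now give the uniqueness theorems.

\begin{theorem}\label{t4.2}{\bf The Density Determines the Potential.}
Suppose that Assumption \ref{a3.1} holds, that $A=\tilde A$, and that
$\Psi(0)=\tP(0)$. Then there is a real function $c(t)$ such that
\begin{equation}\label{4.1}
V(t,x)-\tilde V(t,x)=c(t)\quad\hbox{almost everywhere in }[0,T]\times X .
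\end{equation}
If $K\ne X$, then $c=0$.
\end{theorem}

\noindent{\it Proof:}
Let $J$ be the set of times at which $\cD(t)=0$ and $\Psi(t)$ is a multiple of
$\tP(t)$. This set is closed, and $0\in J$ because $F_0(1)=0$. Let $t_0\in J$ with
$t_0<T$. We prove that $I=[t_0,t_0+\delta]$ is contained in $J$ for small $\delta$.

By continuity we can assume that $\cD\le\varepsilon_0$ on $I$. If $X=\R^d$, every
minimizer has a Lipschitz phase, since $X$ is simply connected. If $X=\T^d$, a
minimizer has the form $u=e^{i(m\cdot x+\lambda)}$, with $m\in\Z^d$ and $\lambda$
periodic and Lipschitz. In this case $\int\alpha=(2\pi)^dm$. By (\ref{3.8}),
$$
|m|\le C\big(\|j-\tilde j\|_1+\cD(t)^{1/2}\big).
$$
As the densities and the magnetic potentials agree,
$$
j-\tilde j=\im(\Psi,\nabla\Psi)-\im(\tP,\nabla\tP).
$$
The right-hand side is continuous in $t$ with values in $L^1$, and it vanishes at
$t_0$. Hence, $m=0$ on $I$ if $\delta$ is small.

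In both cases the second condition of Theorem \ref{t3.5} holds. It follows that
$\cD=0$ on $I$, and that $\alpha=0$ for almost every $t\in I$. At these times $u$ is
constant, and by (\ref{3.3}) $t\in J$. As $J$ is closed, $I\subset J$. We conclude
that $J=[0,T]$.

By Lemma \ref{l4.1}, $V-\tilde V$ is locally constant on the open set
$\{\rho(t,\cdot)>0\}$, for almost every $t$. It is zero on the open set
$X\setminus K$. These two sets cover $X$, which is connected. This proves the
theorem.
\hfill$\Box$

\begin{theorem}\label{t4.3}{\bf The Density and the Current Determine the Fields.}
Suppose that Assumption \ref{a3.1} holds, that $j=\tilde j$, that $\Psi(0)=\tP(0)$,
and that $A-\tilde A\in C^1([0,T]\times X)$. Then there is a real function
$\lambda\in C^1([0,T]\times\R^d)$, with $e^{i\lambda}$ and $\partial_t\lambda$
single-valued on $X$, such that
\begin{equation}\label{4.2}
A=\tilde A+\nabla\lambda,\qquad V=\tilde V-\partial_t\lambda+c(t).
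\end{equation}
\end{theorem}

\noindent{\it Proof:}
By Theorem \ref{t3.5} and continuity, $\cD=0$ on $[0,T]$, and $a=0$ for almost every
$t$. At these times $A-\tilde A=-i\bar u\nabla u$. Hence, $A-\tilde A$ is a closed
one-form with periods in $2\pi\Z$. By continuity this is true for every $t$, and the
periods are independent of $t$.

Define $\lambda(t,x):=\int_0^x(A-\tilde A)$ on $\R^d$. Then $e^{i\lambda}$ and
$\partial_t\lambda$ are functions on $X$. They are bounded and Lipschitz in $x$,
since $A-\tilde A$ is supported in $K$. The function
$\Psi^\sharp:=\Gamma_{e^{i\lambda}}\tP$ is a regular solution with potentials
$(A,\tilde V-\partial_t\lambda)$. For almost every $t$ the minimizer is a constant
multiple of $e^{i\lambda}$. Then $\Psi(t)$ is a multiple of $\Psi^\sharp(t)$, for
these times and by continuity for all times.

By Lemma \ref{l4.1}, $V-\tilde V+\partial_t\lambda$ is locally constant where
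$\rho>0$. It is also locally constant outside $K$, where $V=\tilde V$ and
$\nabla\partial_t\lambda=0$. Hence, it is constant on $X$.
\hfill$\Box$

\medskip
We turn to atoms, molecules and crystals. Let $d=3$. For $X=\R^3$ put
$v_C(x):=1/|x|$. For $X=\T^3$ let $v_C$ be the periodic Coulomb potential. It is
real, even, smooth away from zero, and equal to $1/|x|$ plus a smooth function near
zero. Given nuclei with charges $Z_k$ at finitely many points $R_k$, let
\begin{equation}\label{4.3}
H_C:=\sum_{j=1}^N\Big(-\Delta_j-\sum_kZ_k\,v_C(x_j-R_k)\Big)+\sum_{i<j}v_C(x_i-x_j).
\end{equation}

\begin{theorem}\label{t4.4}{\bf Coulomb Systems.}
Let $\Psi_0$ be a normalized vector in the domain of $|H_C|^{3/2}$, for example any
eigenfunction of $H_C$. Let $v$ and $\tilde v$ be real and measurable, with
$$
\int_0^T\big(\|v(t)\|_{W^{3,\infty}}+\|\tilde v(t)\|_{W^{3,\infty}}\big)\,dt<\infty .
$$
Let $\rho$ and $\tilde\rho$ be the densities of the evolutions of $\Psi_0$ under
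$H_C$ with the additional one-body potentials $v$ and $\tilde v$. Suppose that
$v=\tilde v$ outside a non-empty compact set $K$ on which $\rho(0,\cdot)>0$, where
$K=\T^3$ is allowed. Let $T_0$ be the first time at which $\rho$ vanishes at a point
of $K$, and $T_0=T$ if there is none.

Then $T_0>0$. If $\rho=\tilde\rho$ for $0\le t<T_0$, then $v-\tilde v$ is independent
of $x$ for almost every $t<T_0$.
\end{theorem}

\noindent{\it Proof:}
By Corollary \ref{c6.2} both solutions are regular. In particular $\rho$ is
continuous, so that $T_0>0$. Assumption \ref{a2.1} follows from Hardy's inequality.
We apply Theorem \ref{t4.2} on $[0,T']$ for every $T'<T_0$.
\hfill$\Box$

\section{The van Leeuwen Theorem}

In this section $X=\T^d$ and $A=0$. The interaction and the prescribed density are as
follows.

\begin{assumption}\label{a5.1}{\rm
$W=\sum_{i<j}w(x_i-x_j)$, where $w\in W^{1,1}(\T^d)$ is real and even, and
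\begin{equation}\label{5.1}
\int\big(w^2+|\nabla w|\big)|\varphi|^2\le C\|\varphi\|_{H^1}^2,
\qquad\varphi\in H^1(\T^d).
\end{equation}
The function $n\in C^2([0,T];C^\infty(\T^d))$ is positive, and $\int n(t)=N$ for all
$t$.}
\end{assumption}

Every smooth even $w$ satisfies (\ref{5.1}). By Hardy's inequality, so does $v_C$
when $d=3$.

\subsection{The Space of States}

The wave functions of a Coulomb system are not smooth. For this reason we only
differentiate them along the translations of the whole system, which commute with
$W$. Let
$$
P:=\sum_{j=1}^N\nabla_j,\qquad
\cS:=\{\Psi\in\cH:\ P^\beta\Psi\in\cH^2\hbox{ for every multi-index }\beta\},
$$
with its natural Fr\'echet topology. This space contains the smooth states. Taking
difference quotients along $P$ we see that it also contains the eigenfunctions of
$H(0,V)$ for smooth $V$.

Let $H_0:=-\sum_j\Delta_j+W+c_1$, with $c_1$ so large that $H_0\ge1$. By (\ref{5.1})
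its domain is $\cH^2$ and its form domain is $\cH^1$. The group $e^{-itH_0}$ commutes
with $P$. Hence, by the Dyson series, if $V\in L^\infty([0,T];H^s)$ for all $s$ and
$\Psi(0)\in\cS$, the solution of (\ref{2.2}) belongs to $C([0,T];\cS)$.

For $\Psi\in\cS$ and an integer $s\ge0$ we denote
$$
Y:=(\Psi,\nabla_1\Psi,\dots,\nabla_N\Psi),\qquad
[Y]_s^2:=\sum_{|\beta|\le s}\int|P^\beta Y|^2,\qquad
\|Y\|_\infty:=\operatorname*{ess\,sup}_x|Y(x)| ,
$$
$$
e_s:=\sum_{|\beta|\le s}\langle P^\beta\Psi,H_0P^\beta\Psi\rangle .
$$
The quantities $e_s$ and $[Y]_s^2$ are equivalent.

The change of variables $y_j=x_j-x$, $j\ge2$, preserves (\ref{2.3}), and it turns $P$
into the gradient in $x$. Hence,
$$
\nabla(\Theta_1,\Theta_2)=(P\Theta_1,\Theta_2)+(\Theta_1,P\Theta_2),
$$
and $[\,\cdot\,]_s$ is the Sobolev norm of a function on $\T^d$ with values in a
Hilbert space. In particular, $\|Y\|_\infty\le C[Y]_s$ if $s>d/2$. We also have
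Moser's inequality (\cite{ta}, Chapter 13, Section 3; the proof is the same for
functions with values in a Hilbert space). For $|\beta|+|\gamma|\le s$,
\begin{equation}\label{5.2}
\big\|\,|P^\beta\Theta_1|\,|P^\gamma\Theta_2|\,\big\|_2
\le C\big(\|\Theta_1\|_\infty[\Theta_2]_s+\|\Theta_2\|_\infty[\Theta_1]_s\big).
\end{equation}
It also applies when a factor is a scalar function of $x$. By symmetry, any particle
can take the place of the first one in these estimates.

\begin{lemma}\label{l5.2}
For $\Psi\in\cS$ let $\mathsf T_{ab}:=4\re(\partial_a\Psi,\partial_b\Psi)$ and
$f:=(\Psi,(\nabla_1W)\Psi)$. A solution in $C([0,T];\cS)$, with
$V\in L^\infty([0,T];H^s)$ for all $s$, satisfies
\begin{equation}\label{5.3}
\partial_t^2\rho+\Delta^2\rho
=2\dv(\rho\nabla V)+\sum_{a,b}\partial_a\partial_b\mathsf T_{ab}+2\dv f .
\end{equation}
Furthermore, $\rho$, $j$, $\mathsf T$ and $f$ depend continuously on $\Psi\in\cS$
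with values in $C^\infty$, and
\begin{equation}\label{5.4}
\|\rho\|_{H^s}+\|j\|_{H^s}+\|\mathsf T\|_{H^s}+\|f\|_{H^s}\le C\|Y\|_\infty[Y]_s .
\end{equation}
\end{lemma}

\noindent{\it Proof:}
In distribution sense,
$$
\partial_tj=2\im(\partial_t\Psi,\nabla\Psi)+\nabla\im(\Psi,\partial_t\Psi).
$$
When we insert (\ref{2.2}), the right-hand side becomes a quadratic expression in
$\Psi(t)$ that is continuous on $\cH^2$. On smooth states, integration by parts shows
that it equals
$$
\tfrac12\nabla\Delta\rho-\tfrac12\dv\mathsf T-\rho\nabla V-f .
$$
By (\ref{5.1}) this expression is also continuous on $\cH^2$, and then the two agree
on $\cH^2$. As $\partial_t\rho=-2\dv j$, we obtain (\ref{5.3}).

In the variables $(x,y)$ the function $\nabla_1W=-\sum_{j\ge2}\nabla w(y_j)$ does not
depend on $x$. Using (\ref{5.1}) in the variable $y_j$,
$$
|(P^\beta\Psi,(\nabla_1W)P^\gamma\Psi)|\le C|P^\beta Y|\,|P^\gamma Y| .
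$$
The remaining statements follow from Leibniz's rule and (\ref{5.2}).
\hfill$\Box$

\medskip
Let us define
$$
h(t,\Psi):=\partial_t^2n+\Delta^2n-\sum_{a,b}\partial_a\partial_b\mathsf T_{ab}-2\dv f .
$$
This function has mean zero. By Lemma \ref{l5.2},
\begin{equation}\label{5.5}
(\partial_t^2+\Delta^2)(\rho-n)=2\dv(\rho\nabla V)-h,\qquad
\|h\|_{H^{s-2}}\le C\big(1+\|Y\|_\infty[Y]_s\big).
\end{equation}
If $\rho=n$, this gives $V$ the same regularity as $Y$. But the equation for $Y$
contains $\nabla V$. This is the loss of one derivative that we have to overcome.

\subsection{Energy Estimates}

In the differentiated equation the term of highest order is $\Psi$ times a real
one-body function, that is, an infinitesimal Dirac factor. As in Section 3, it is
controlled by the continuity equation.

\begin{lemma}\label{l5.3}
Let $\Psi\in C([0,T_1];\cS)$ be a solution with $V\in C([0,T_1];C^\infty)$. Suppose
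that
\begin{equation}\label{5.6}
\int\partial^\beta V\;\partial^\beta\partial_t(\rho-n)=0,\qquad|\beta|\le s .
\end{equation}
Then,
\begin{equation}\label{5.7}
\frac{de_s}{dt}\le C\|V\|_\infty\,e_s
+C\|V\|_{H^s}\big(1+\|Y\|_\infty\,e_s^{1/2}\big).
\end{equation}
\end{lemma}

\noindent{\it Proof:}
Let $|\beta|\le s$ and $\Theta:=P^\beta\Psi$. Then
$i\partial_t\Theta=(H_0-c_1)\Theta+P^\beta(\hat V\Psi)$. Hence,
\begin{equation}\label{5.8}
\begin{split}
\frac d{dt}\langle\Theta,H_0\Theta\rangle
={}&2\im\langle(W+c_1)\Theta,P^\beta(\hat V\Psi)\rangle\\
&+2\sum_j\im\big\langle\nabla_j\Theta,\,
P^\beta\big(\hat V\nabla_j\Psi+\nabla V(x_j)\Psi\big)\big\rangle .
\end{split}
\end{equation}
By (\ref{5.1}), $\|(W+c_1)\Theta\|+\|\nabla_j\Theta\|\le Ce_s^{1/2}$. By Leibniz's
rule, each of the functions
$$
P^\beta(\hat V\Psi),\qquad P^\beta(\hat V\nabla_j\Psi),\qquad
P^\beta(\nabla V(x_j)\Psi)-(\partial^\beta\nabla V)(x_j)\Psi
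$$
is a sum of products of a derivative of $V$, at the position of one particle, with a
$P$-derivative of a component of $Y$. The total order is at most $s$. For the third
function we use that at least one $P$ falls on $\Psi$, and that $P\Psi$ is a sum of
components of $Y$. By (\ref{5.2}) their norms are bounded by
$$
C\big(\|V\|_\infty\,e_s^{1/2}+\|V\|_{H^s}\|Y\|_\infty\big).
$$

By symmetry, the only remaining term in (\ref{5.8}) is
$$
M:=-2\int\partial^\beta\nabla V\cdot\im(\Psi,P^\beta\nabla_1\Psi).
$$
We have that $\im(\Psi,P^\beta\nabla_1\Psi)=\partial^\beta j-E$, where
$$
E:=\sum_{0\ne\gamma\le\beta}\binom\beta\gamma
\im(P^\gamma\Psi,P^{\beta-\gamma}\nabla_1\Psi).
$$
In $\dv E$ there are $|\beta|$ derivatives, distributed between $P\Psi$ and
$\nabla_1\Psi$. Then, by (\ref{5.2}), $\|\dv E\|_2\le C\|Y\|_\infty e_s^{1/2}$. We
integrate by parts, and we use $\partial_t\rho=-2\dv j$ and (\ref{5.6}), to obtain
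$$
M=-\int\partial^\beta V\;\partial^\beta\partial_tn-2\int\partial^\beta V\,\dv E .
$$
Thus $|M|\le C\|V\|_{H^s}(1+\|Y\|_\infty e_s^{1/2})$. Summing over $\beta$ we get
(\ref{5.7}).
\hfill$\Box$

\medskip
We need an approximation that keeps (\ref{5.6}). To this end we prescribe only
finitely many Fourier coefficients of the density. Let $E_L$ be the space of real
trigonometric polynomials of degree at most $L$ and mean zero, and let $\Pi_L$ be the
orthogonal projection onto $E_L$. If $\Psi$ has positive density $\rho$, we define
$V_L(t,\Psi)\in E_L$ by
\begin{equation}\label{5.9}
2\,\Pi_L\dv(\rho\nabla V_L)=\Pi_Lh(t,\Psi).
\end{equation}
This is a linear system with a definite matrix. We fix an integer $s_0>d/2+2$.

\begin{lemma}\label{l5.4}
Suppose that $\rho\ge c>0$ and $e_{s_0}\le B$. For every $s\ge s_0$ there is a
constant $C=C(s,c,B)$, independent of $L$, such that
\begin{equation}\label{5.10}
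\|V_L\|_{H^s}\le C\big(1+e_s^{1/2}\big).
\end{equation}
\end{lemma}

\noindent{\it Proof:}
Write $V=V_L$. Testing (\ref{5.9}) with $V$ we get $\|V\|_{H^1}\le C$. Next we test
with $\partial^{2\beta}V\in E_L$, for $|\beta|\le s-1$. By (\ref{5.2}),
$$
\|\partial^\beta(\rho\nabla V)-\rho\,\partial^\beta\nabla V\|_2
\le C\big(\|\nabla\rho\|_\infty\|V\|_{H^{s-1}}+\|\rho\|_{H^{s-1}}\|\nabla V\|_\infty\big).
$$
Using (\ref{5.4}) and (\ref{5.5}) we obtain
$$
\|V\|_{H^s}\le C\big(1+e_s^{1/2}\big)\big(1+\|\nabla V\|_\infty\big)+C\|V\|_{H^{s-1}} .
$$
By interpolation,
$\|V\|_{H^{s-1}}\le\epsilon\|V\|_{H^s}+C_\epsilon\|V\|_{H^1}$. For $s=s_0$ we also
have $\|\nabla V\|_\infty\le C\|V\|_{H^{s_0-1}}$, and (\ref{5.10}) follows in this
case. In particular, $\|\nabla V\|_\infty\le C$. The general case then follows from
the same inequality.
\hfill$\Box$

\subsection{Existence of the Potential}

Let $\rho_0$ and $j_0$ be the density and the current of the initial state. By
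(\ref{2.6}) the following conditions are necessary:
\begin{equation}\label{5.11}
\rho_0=n(0),\qquad-2\dv j_0=\partial_tn(0).
\end{equation}

\begin{theorem}\label{t5.5}{\bf Every Smooth Positive Density Has a Potential.}
Suppose that Assumption \ref{a5.1} holds and that $\Psi_0\in\cS$ satisfies
(\ref{5.11}). Then there are a maximal interval $I$, equal to $[0,T]$ or to $[0,T_*)$
with $0<T_*\le T$, and a real potential $V\in C(I;C^\infty(\T^d))$ with mean zero,
such that the solution with $\Psi(0)=\Psi_0$ has density $n$ on $I$.

Up to a function of time, $V$ is the only potential for which a regular solution with
initial state $\Psi_0$ has density $n$. If $I\ne[0,T]$, then $[Y]_\sigma$ is
unbounded on $I$ for every integer $\sigma>d/2$.
\end{theorem}

\noindent{\it Proof:}
Solutions in $C(I;\cS)$ are regular on compact intervals. Hence, uniqueness follows
from Theorem \ref{t4.2}. We prove existence in four steps.

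1. Consider (\ref{2.2}) with $V=V_L(t,\Psi(t))$, in the Banach space with norm
$e_{s_0}^{1/2}$. The group $e^{-itH_0}$ is isometric on this space. On the open set
where $\min\rho>0$ the nonlinear term is continuous in $t$ and locally Lipschitz in
$\Psi$. By the contraction principle there is a local solution $\Psi_L$, and it
continues as long as $e_{s_0}$ and $1/\min\rho$ stay bounded. Its potential is
smooth in $x$, so that $\Psi_L$ is continuous with values in $\cS$.

Let $\rho_L$ be its density. By (\ref{5.5}) and (\ref{5.9}), the function
$\Pi_L(\rho_L-n)$ is annihilated by $\partial_t^2+\Delta^2$. By (\ref{5.11}) it has
zero Cauchy data. Hence,
\begin{equation}\label{5.12}
\Pi_L(\rho_L-n)=0 .
\end{equation}
As $V_L\in E_L$, condition (\ref{5.6}) holds for all $\beta$.

2. Let $c:=\frac12\min n$ and $B:=e_{s_0}(0)+1$. As long as $\rho_L\ge c$ and
$e_{s_0}\le B$, Lemmata \ref{l5.3} and \ref{l5.4} and (\ref{5.4}) give
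$$
\frac{de_s}{dt}\le C(s,c,B)\,(1+e_s)\quad(s\ge s_0),\qquad
\|\partial_t\rho_L\|_\infty\le C(B).
$$
We use first the case $s=s_0$ and the last estimate. They show that both conditions
persist on an interval $[0,T_1]$, where $T_1>0$ depends only on $B$, $n$, $w$, $N$
and $d$. On this interval every $e_s$ and every $\|V_L\|_{H^s}$ is bounded uniformly
in $L$.

3. The functions $\Psi_L$ are bounded in $\cH^1$, and their time derivatives are
bounded in $\cH^{-1}$. By the Arzel\`a-Ascoli theorem a subsequence converges in
$C([0,T_1];\cH)$ to a function $\Psi$. We can also assume that $V_L\to V$ weak-$*$ in
$L^\infty([0,T_1];H^s)$ for all $s$. Passing to the limit in Duhamel's formula we see
that $\Psi$ solves the linear equation with potential $V$. Hence,
$\Psi\in C([0,T_1];\cS)$.

By (\ref{5.12}), and since $\int\rho_L=\int n$, the density of $\Psi$ is $n$. Then,
by (\ref{5.5}),
\begin{equation}\label{5.13}
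2\dv(n\nabla V)=h(t,\Psi),
\end{equation}
and elliptic regularity gives $V\in C([0,T_1];C^\infty)$. By uniqueness there is a
maximal interval $I$.

4. Suppose that $[Y]_\sigma$ is bounded on $I$ for an integer $\sigma>d/2$. Then
$\|Y\|_\infty$ is bounded. By (\ref{5.13}) and (\ref{5.5}),
$\|V\|_{H^s}\le C(1+e_s^{1/2})$ for all $s\ge1$. Taking $s=\sigma$ we find that
$\|V\|_\infty$ is bounded. By Lemma \ref{l5.3} and Gronwall's inequality, $e_{s_0}$
is bounded on $I$. The analogue of (\ref{5.11}) holds at each time of $I$. Hence, we
can restart the construction at any time of $I$, with a step of fixed length. It
follows that $I=[0,T]$.
\hfill$\Box$

\begin{theorem}\label{t5.6}{\bf Global Existence in One Dimension.}
In Theorem \ref{t5.5} suppose that $d=1$ and that $w$ and $\Psi_0$ are smooth. Then
$I=[0,T]$.
\end{theorem}

\noindent{\it Proof:}
The solution is smooth in all the space variables. A subscript $x$ denotes the
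derivative in $x_1$, with the other positions fixed. We denote
$$
\tau:=|\Psi_x|^2,\qquad\kappa:=\im(\Psi_x,\Psi_{xx}),\qquad Q:=\int|\Psi_{xx}|^2 .
$$
By symmetry, $[Y]_1^2\le C(1+Q)$. It is therefore enough to bound $Q$ on $I$.

By (\ref{5.8}) with $\beta=0$, $de_0/dt=-\int V\partial_tn$. Let $\varphi$ be the
solution with mean zero of $(n\varphi_x)_x=\partial_tn$. By (\ref{5.13}),
$$
\Big|\int V\partial_tn\Big|=\frac12\Big|\int\varphi\,h\Big|\le C(1+e_0).
$$
Hence, $e_0$ and $\int\tau$ are bounded. As $j_x=-\partial_tn/2$ and
$\int|j|\le Ce_0^{1/2}$, both $j$ and $j_x$ are bounded. By the one-dimensional
Sobolev inequality,
\begin{equation}\label{5.14}
\|\tau\|_\infty+\int\tau^2\le C\big(1+Q^{1/2}\big).
\end{equation}

We integrate (\ref{5.13}) once. We have that $|f|\le Cn$, and the constant of
integration is bounded because $\int V_x=0$ and $\int\tau\le C$. Thus,
\begin{equation}\label{5.15}
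V_x=-\frac{2\tau_x}n+r,\qquad|r|\le C .
\end{equation}

Differentiating (\ref{2.2}) twice in $x$, and using
$\im(\Psi_{xx},\Psi)=\partial_tn/2$, we get
\begin{equation}\label{5.16}
\frac{dQ}{dt}=\int V_{xx}\,\partial_tn-4\int V_x\,\kappa+O(1+Q)
=8\int\frac{\tau_x\kappa}n+O(1+Q).
\end{equation}
In the last step we used (\ref{5.15}). The integral that contains $V_{xx}$ is bounded
after two integrations by parts.

For fixed $x$, all the terms of the Hamiltonian other than $-\partial_x^2$ are
symmetric operators in $\cK$. Hence,
$$
\partial_t\tau=-2\kappa_x-2V_x\,j+O(\tau^{1/2}).
$$
By (\ref{5.14}) and (\ref{5.15}),
$$
\frac d{dt}\int\frac{\tau^2}n
=4\int\frac{\tau_x\kappa}n-4\int\frac{\tau\kappa\,n_x}{n^2}
+8\int\frac{\tau\tau_x\,j}{n^2}+O(1+Q).
$$
The second integral is bounded by
$C\|\tau\|_\infty\|\tau\|_1^{1/2}Q^{1/2}\le C(1+Q)$. After an integration by parts,
the third is bounded by $C\int\tau^2$. Together with (\ref{5.16}) this gives
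$$
\frac d{dt}\Big(Q-2\int\frac{\tau^2}n\Big)\le C(1+Q).
$$
By (\ref{5.14}) and Gronwall's inequality, $Q$ is bounded.
\hfill$\Box$

\begin{corollary}\label{c5.7}{\bf The Kohn-Sham Potential.}
Consider $N$ fermions on $\T^d$ with an interaction as in Assumption \ref{a5.1}, for
example the Coulomb interaction for $d=3$. Let the external potential belong to
$C([0,T];C^\infty)$, and let the initial state belong to $\cS$ and have positive
density. Let $n$ be the density of this system.

Then there are smooth Slater determinants that satisfy (\ref{5.11}). For each of them
there are $T_1>0$ and a unique $V_{KS}\in C([0,T_1];C^\infty)$ with mean zero, such
that the non-interacting system with potential $V_{KS}$ has density $n$ on $[0,T_1]$.
If $d=1$, $V_{KS}$ exists as long as $n$ is positive.
\end{corollary}

\noindent{\it Proof:}
By Lemma \ref{l5.2}, $n\in C^2([0,T];C^\infty)$, and $n>0$ for small times. We use
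the orbitals of Harriman \cite{ha}. Write $x=(x^1,x')$ and $n_0=n(0)$, and put
$$
S(x):=\frac{2\pi}N\int_0^{x^1}\!\!\int_{\T^{d-1}}n_0(s,x')\,dx'\,ds,\qquad
\varphi_k:=\Big(\frac{n_0}N\Big)^{1/2}e^{ikS},\quad k=1,\dots,N,
$$
all with the same spin. These functions are smooth on $\T^d$ and orthonormal. Their
Slater determinant has density $n_0$; let $j_1$ be its current.

Multiplication by a Dirac factor $e^{i\hat\lambda}$ gives another Slater determinant,
with the same density and with current $j_1+n_0\nabla\lambda$. We choose $\lambda$ as
a solution of
$$
\dv(n_0\nabla\lambda)=-\tfrac12\partial_tn(0)-\dv j_1 .
$$
Then (\ref{5.11}) holds. The corollary follows from Theorems \ref{t5.5} and
\ref{t5.6} with $w=0$.
\hfill$\Box$

\section{Appendix}

Here we prove that the solutions in Theorem \ref{t4.4} are regular. The operator
$H_C$ in (\ref{4.3}) is self-adjoint on $\cH^2$, it is bounded below, and its form
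domain is $\cH^1$. Hence, the domain of $|H_C|^{3/2}$ is
$$
\mathcal Y:=\{\Psi\in\cH^2:\ H_C\Psi\in\cH^1\},
$$
with a norm equivalent to $\|\Psi\|_{H^2}+\|H_C\Psi\|_{H^1}$.

Let $\chi$ be a smooth radial function, equal to one near zero and supported in the
unit ball. Put $\phi(x):=\chi(x)|x|$, periodized if $X=\T^3$. Following \cite{hhs} we
define
$$
\mathsf F:=-\sum_{j,k}\frac{Z_k}2\,\phi(x_j-R_k)+\frac14\sum_{i<j}\phi(x_i-x_j).
$$
In this Appendix $\nabla$ and $\Delta$ act on all the variables.

\begin{lemma}\label{l6.1}
Multiplication by $e^{\mathsf F}$ is an isomorphism from $\cH^3$ onto $\mathcal Y$.
\end{lemma}

\noindent{\it Proof:}
The functions $\mathsf F$ and $\nabla\mathsf F$ are bounded, and
$$
|\nabla^2\mathsf F|\le C\Big(1+\sum_{j,k}|x_j-R_k|^{-1}+\sum_{i<j}|x_i-x_j|^{-1}\Big).
$$
By Hardy's inequality, multiplication by a component of $\nabla\mathsf F$ is bounded
on $H^1$, and multiplication by $e^{\pm\mathsf F}$ is bounded on $H^1$ and on $H^2$.

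Since $\Delta|x|=2/|x|$ in three dimensions, the potential in (\ref{4.3}) equals
$\Delta\mathsf F+b$, where $b$ is smooth and bounded with all its derivatives. Then,
for $\Theta\in\cH^2$,
$$
e^{-\mathsf F}H_C\,e^{\mathsf F}\Theta+\Delta\Theta
=-2\nabla\mathsf F\cdot\nabla\Theta+\big(b-|\nabla\mathsf F|^2\big)\Theta .
$$
The $H^1$ norm of the right-hand side is at most $C\|\Theta\|_{H^2}$. Therefore,
$e^{\mathsf F}\Theta\in\mathcal Y$ if and only if $\Theta\in\cH^2$ and
$\Delta\Theta\in\cH^1$, that is, $\Theta\in\cH^3$. The norms are equivalent.
\hfill$\Box$

\begin{corollary}\label{c6.2}
Let $\Psi_0\in\mathcal Y$ be normalized, and let $v$ be real and measurable with
$\int_0^T\|v(t)\|_{W^{3,\infty}}dt<\infty$. Then the evolution of $\Psi_0$ under
$H_C+\hat v(t)$ belongs to $C([0,T];\mathcal Y)$, and it is a regular solution.
\end{corollary}

\noindent{\it Proof:}
The group $e^{-itH_C}$ is bounded and strongly continuous on $\mathcal Y$.
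Multiplication by $\hat v(t)$ commutes with $e^{\mathsf F}$. Then, by Lemma
\ref{l6.1}, it is bounded on $\mathcal Y$ with norm at most
$C\|v(t)\|_{W^{3,\infty}}$. Hence, the Dyson series converges in
$C([0,T];\mathcal Y)$, and its sum is a solution in the sense of Section 2.

Write $\Psi=e^{\mathsf F}\Theta$. As a function of $x_1$, $\Theta(t)$ is bounded in
$H^3(X;\cK)$. Since $3>1+3/2$, Sobolev's inequality shows that
$|\Theta|+|\nabla_1\Theta|$ is bounded uniformly in $t$ and $x_1$. As $\mathsf F$ and
$\nabla\mathsf F$ are bounded, the same is true of $|\Psi|+|\nabla_1\Psi|$.
\hfill$\Box$

\end{document}
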